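\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Oil displacement by slug injection with three or more phases: global solutions of the Corey model for large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the one-dimensional hyperbolic model of an Enhanced Oil Recovery (EOR) flood with any number of immiscible phases, power-law (Corey) mobilities with a common exponent, and an adsorbing chemical dissolved in water. For two phases the Lagrange coordinates split the model into scalar equations. For three phases they do not: the saturations obey a system that has an umbilic point and is not genuinely nonlinear, and its large-data theory has been essentially confined to Riemann problems. We prove that a global weak solution exists for all viscosities, all measurable initial and injected saturations, and all concentration data of locally bounded variation. It is a strong limit of the fully implicit upwind scheme. Without the chemical we also prove that vanishing viscosity approximations are strongly compact, that entropy solutions attain their data strongly, and that every limit of rapidly alternating water and gas slugs solves the problem of simultaneous injection. The proof uses a conformal map onto a slit strip, which generates a large family of convex entropies. Analytic continuation along a slit replaces genuine nonlinearity in the method of compensated compactness.
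\end{abstract}

\section{Introduction}

When advection dominates, Enhanced Oil Recovery (EOR) processes are described by hyperbolic conservation laws. This paper concerns the system
\begin{equation}\label{eq:main}
\begin{cases}
s_t+f(s,c)_x=0,\\
(cs_1+a(c))_t+(cf_1(s,c))_x=0,
\end{cases}
\qquad
f_i=\frac{\lambda_i}{\lambda_1+\dots+\lambda_N},\quad \lambda_i=\frac{s_i^n}{\mu_i(c)} .
\end{equation}
Here $(x,t)\in Q=(0,\infty)^2$. The vector $s=(s_1,\dots,s_N)$ lists the saturations of $N\geq2$ immiscible phases, the first of which is water. The water carries a chemical with concentration $c$ and adsorption $a(c)$. The mobilities $\lambda_i$ are of Corey type, with exponent $n>1$ and viscosities $\mu_i$.

We are interested in the injection problem
\begin{equation}\label{eq:data}
(s,c)(x,0)=(s_{init},c_{init})(x),\qquad (s,c)(0,t)=(s_{inj},c_{inj})(t).
\end{equation}
Piecewise constant injection data describe a train of slugs. The main examples are a polymer slug followed by water, and water alternating with gas (WAG). If the chemical is absent, \eqref{eq:main} becomes the multiphase Buckley--Leverett system
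\begin{equation}\label{eq:BL}
s_t+f(s)_x=0 .
\end{equation}

The case $N=2$ is well studied, also for more general flow functions. The Riemann problem was solved in \cite{JnW}, and existence theorems for models without adsorption can be found in \cite{Temple,GS}. The Lagrange coordinates of \cite{PBS} turn the system into two scalar equations that are solved one after the other. This splitting underlies the uniqueness theorems of \cite{RM,PR}. Matveenko and Rastegaev \cite{MR} used it to construct the solution for one chemical slug and to justify the Jouguet principle. Their paper is our starting point: we ask whether slug problems remain solvable when the injected agent forms a phase of its own.

For $N=3$ the splitting no longer leads to scalar equations, and the difficulty is already present in \eqref{eq:BL}. The two characteristic speeds coincide at an interior umbilic point and at the vertices of the saturation triangle, and genuine nonlinearity fails. There is an extensive literature on Riemann problems, mostly with $n=2$; see \cite{IMPT,MP,Azevedo,LLPM,LFSM} and references therein. It does not cover even a single gas slug followed by water, since the waves from the two ends of the slug interact. The general theory \cite{BB} needs strict hyperbolicity and small variation. Large-data existence is known for some related models: certain quadratic fluxes with an umbilic point \cite{CK}, triangular simplifications of three-phase flow \cite{KMR}, and parabolic models with capillarity \cite{FS}. We know of no such theorem for \eqref{eq:BL} with $N\geq3$, even for $n=2$ and equal viscosities.

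We prove that \eqref{eq:main}--\eqref{eq:data} has a global solution for every $N$, every $n>1$ and arbitrary viscosities (Theorem~\ref{thm:exist}). The saturation data are only measurable, and they may take values at umbilic points and at states where some phases are missing. For \eqref{eq:BL} we also obtain strong traces, compactness under weak convergence of the data, and compactness of vanishing viscosity approximations (Theorem~\ref{thm:BL}). We do not prove uniqueness, so all limits are taken along subsequences.

The proof follows the compensated compactness method of Tartar \cite{Tartar} and DiPerna \cite{DiPerna}, with entropies of disjoint supports as in Serre \cite{Serre}. Our entropies come from a generating function $G$. It is the homogeneous version of a function known in the integrability theory of chromatography equations, due to Ferapontov and Tsarev \cite{FT} and Pavlov \cite[Sect.~4]{Pavlov}. Viewing such functions as slit maps goes back to Gibbons and Tsarev \cite{GT}. These works treat smooth solutions. We add two observations. First, the inverse of $G$ produces \emph{convex} entropies, which control all the others up to the umbilic points and the boundary. Second, persistent oscillations would make a certain holomorphic function real along a whole ray, which contradicts its behaviour at infinity. Analyticity in an entropy parameter was used differently in \cite{HW}, for isothermal gas dynamics.

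The text is organized as follows. Sect.~\ref{sec:restr} lists the assumptions. Sect.~\ref{sec:adm} defines admissible solutions and states the theorems. Sect.~\ref{sec:map} introduces the conformal transformation, and Sect.~\ref{sec:entropy} builds entropies from it. Sect.~\ref{sec:compact} proves compactness. Sect.~\ref{sec:sol} constructs the solutions and their traces. Sect.~\ref{sec:ex} gives examples.

\section{Restrictions on problem parameters}\label{sec:restr}

The saturations lie in the simplex $\Delta=\{s: s_i\geq0,\ \sum s_i=1\}$, whose relative interior is denoted by $\Delta^\circ$. We assume the following.
\begin{itemize}
\item[(F1)] The exponent $n>1$ is a real number common to all phases.
\item[(F2)] The viscosities $\mu_i\in\mathcal C^1([0,1])$ are positive.
\item[(A1)] The adsorption $a$ is continuous and non-decreasing on $[0,1]$.
\item[(S1)] The data $s_{init},s_{inj}\colon(0,\infty)\to\Delta$ are measurable.
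\item[(S2)] The data $c_{init},c_{inj}\colon(0,\infty)\to[0,1]$ have finite variation on bounded intervals.
\end{itemize}
Constant residual saturations and end-point permeabilities are absorbed by the usual normalization. Gravity and unequal exponents are outside the scope of the paper.

Throughout we use the notation
\[
m_i=\mu_i^{1/(n-1)},\qquad u_i=\frac{s_i}{m_i},\qquad \theta_i=u_i^{n-1},\qquad D=\sum_i\lambda_i,
\]
so that $\lambda_i=m_iu_i^n=s_i\theta_i$. In \eqref{eq:BL} every $u_i$ then satisfies the same equation $u_t+(u^n/D)_x=0$. Our entropies will be further, complex-valued, solutions of this equation.

For functions on $\Delta^\circ$, the symbol $d$ denotes the differential in $s$ at fixed $c$. It acts on tangent vectors $b$, that is, real vectors with $\sum b_i=0$. We put $X_i=b_i/s_i$ and $\bar X=\sum f_iX_i$. Then
\begin{equation}\label{eq:df}
dD[b]=nD\bar X,\qquad df_i[b]=nf_i(X_i-\bar X).
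\end{equation}
The map $f$ is Lipschitz on $\Delta\times[0,1]$. For fixed $c$ it is a homeomorphism of $\Delta$ and a diffeomorphism of $\Delta^\circ$, with inverse
\begin{equation}\label{eq:inverse}
s_i=\frac{(\mu_if_i)^{1/n}}{\sum_j(\mu_jf_j)^{1/n}} .
\end{equation}
This inverse is continuous in $(f,c)$ and uniformly Lipschitz in $c$.

\section{Admissible solutions of the multiphase flood system}\label{sec:adm}

\subsection{Entropy pairs}

\begin{definition}
For fixed $c$, an \emph{entropy pair} consists of functions $\eta,q\in\mathcal C(\Delta)\cap\mathcal C^2(\Delta^\circ)$ with
\begin{equation}\label{eq:pair}
dq=d\eta\circ df\quad\text{in }\Delta^\circ .
\end{equation}
It is a \emph{convex pair} if $\eta$ is convex. A \emph{convex family} is a pair of Lipschitz functions on $\Delta\times[0,1]$ that is a convex pair for every $c$.
\end{definition}

We write $\tilde q=q\circ f^{-1}$. One explicit convex pair is
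\begin{equation}\label{eq:log}
\eta_0=\sum_i s_i(n\ln s_i-\ln\mu_i),\qquad \tilde q_0=\sum_i f_i\ln f_i .
\end{equation}
Indeed, $d\eta_0=\sum\ln\lambda_i\,ds_i$ and $dq_0=\sum\ln\lambda_i\,df_i$. The Hessians of $\eta_0$ and $\tilde q_0$ are both at least $|b|^2$.

\begin{lemma}\label{lem:flux}
If $(\eta,q)$ is a convex pair, then $\tilde q$ is convex and $d\tilde q(f(s))=d\eta(s)$ for $s\in\Delta^\circ$.
\end{lemma}
\begin{proof}
The identity is \eqref{eq:pair}. Put $A=df(s)$. By \eqref{eq:df},
\[
\sum_i\frac{(Ab)_ib_i'}{s_i}=n\sum_if_i(X_i-\bar X)(X_i'-\bar X').
\]
This form is symmetric and positive definite on tangent vectors, so $A$ is diagonalizable with positive eigenvalues $\sigma_j$. Differentiating the identity gives $d^2\tilde q[Ab,Ab']=d^2\eta[b,Ab']$. The left side is symmetric, so distinct eigenspaces of $A$ are orthogonal for $d^2\eta$. Decomposing $b=\sum b^{(j)}$ along them, we get $d^2\tilde q[Ab,Ab]=\sum\sigma_j\,d^2\eta[b^{(j)},b^{(j)}]\geq0$.
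\end{proof}

\subsection{Admissible weak solutions}

Write \eqref{eq:main} as $U_t+F_x=0$, where $U=(s,cs_1+a(c))$ and $F=(f,cf_1)$.

\begin{definition}
A measurable map $(s,c)\colon Q\to\Delta\times[0,1]$ is an \emph{admissible solution} of \eqref{eq:main}--\eqref{eq:data} if the following conditions hold.
\begin{itemize}
\item[(W1)] For all $\phi\in\mathcal C_c^\infty(\mathbb R^2)$,
\[
\iint_Q(U\phi_t+F\phi_x)\,dx\,dt+\int_0^\infty U_{init}\,\phi(x,0)\,dx+\int_0^\infty F_{inj}\,\phi(0,t)\,dt=0 .
\]
\item[(W2)] We have $c\in BV_{loc}(Q)$, and for every $c_*\in[0,1]$, in the sense of distributions in $Q$,
\[
\big(|c-c_*|s_1+|a(c)-a(c_*)|\big)_t+\big(|c-c_*|f_1\big)_x\leq0 .
\]
\item[(W3)] For every convex family, $\eta(s,c)_t+q(s,c)_x$ is a locally finite measure in $Q$.
\end{itemize}
An \emph{entropy solution} of \eqref{eq:BL} with data $s_{init},s_{inj}$ is a measurable map $s\colon Q\to\Delta$ that satisfies (W1) with $U=s$, $F=f$, and
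\begin{equation}\label{eq:ineq}
\eta(s)_t+q(s)_x\leq0\quad\text{for every convex pair.}
\end{equation}
\end{definition}

\subsection{The existence theorems}

We approximate \eqref{eq:main} by the fully implicit upwind scheme of reservoir simulation,
\begin{equation}\label{eq:scheme}
\frac{U_j^l-U_j^{l-1}}{\delta t}+\frac{F_j^l-F_{j-1}^l}{\delta x}=0,\qquad j,l\geq1 .
\end{equation}
The states $(s_j^0,c_j^0)$ and $(s_0^l,c_0^l)$ are cell averages of the data. The approximate solution equals $(s_j^l,c_j^l)$ on $((j-1)\delta x,j\delta x]\times((l-1)\delta t,l\delta t]$. We require $c_j^l$ to lie between $c_j^{l-1}$ and $c_{j-1}^l$, which is automatic if $a$ is strictly increasing.

\begin{theorem}\label{thm:exist}
Under the assumptions of Sect.~\ref{sec:restr} the scheme is solvable for all $\delta x,\delta t>0$. Every sequence of approximate solutions with $\delta x,\delta t\to0$ has a subsequence converging almost everywhere in $Q$ to an admissible solution of \eqref{eq:main}--\eqref{eq:data}. If $c_{init}=c_{inj}=0$, the limit is an entropy solution of \eqref{eq:BL}.
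\end{theorem}

\begin{theorem}\label{thm:BL}
The system \eqref{eq:BL} has the following properties for all $N\geq2$, $n>1$ and $\mu_i>0$.
\begin{enumerate}
\item Let $s_{init}\colon\mathbb R\to\Delta$ be measurable, with no component equal to zero almost everywhere. Let $s^\varepsilon$ solve $s_t+f(s)_x=\varepsilon s_{xx}$ on $\mathbb R\times(0,\infty)$ with these data. Every sequence $\varepsilon\to0$ has a subsequence along which $s^\varepsilon$ converges almost everywhere to a weak solution of the Cauchy problem satisfying \eqref{eq:ineq}.
\item Let $s^k$ be entropy solutions in $Q$ with $s^k_{init}\rightharpoonup s_{init}$ and $f(s^k_{inj})\rightharpoonup f(s_{inj})$ weakly-$*$ in $L^\infty$. Then a subsequence converges almost everywhere to an entropy solution with data $s_{init},s_{inj}$.
\item Every entropy solution in $Q$ attains its data strongly: for all $T>0$,
\[
\operatorname*{ess\,lim}_{x\to0}\int_0^T|s(x,t)-s_{inj}(t)|\,dt=
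\operatorname*{ess\,lim}_{t\to0}\int_0^T|s(x,t)-s_{init}(x)|\,dx=0 .
\]
\end{enumerate}
\end{theorem}

In part 1, a phase that is absent from the data can simply be removed from the system. Both theorems rest on one compactness result.

\begin{theorem}\label{thm:compact}
Let $\Omega\subset\mathbb R^2$ be open, and let $(s^k,c^k)\colon\Omega\to\Delta\times[0,1]$ be measurable, with $c^k\to c$ almost everywhere. Suppose that for every convex family the sequence $\eta(s^k,c^k)_t+q(s^k,c^k)_x$ is precompact in $H^{-1}_{loc}(\Omega)$. Then a subsequence of $s^k$ converges almost everywhere.
\end{theorem}

We use two classical facts \cite{Murat,Tartar}; see also \cite{Dafermos}. Let $(\eta^k,q^k)$ and $(\hat\eta^k,\hat q^k)$ be bounded in $L^\infty(\Omega)$.
\begin{itemize}
\item \emph{Murat's lemma.} If $\eta^k_t+q^k_x$ is the sum of a locally bounded sequence of measures and a sequence precompact in $H^{-1}_{loc}$, then it is precompact in $H^{-1}_{loc}$.
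\item \emph{Div-curl lemma.} If $\eta^k_t+q^k_x$ and $\hat\eta^k_t+\hat q^k_x$ are precompact in $H^{-1}_{loc}$, and the four sequences have weak-$*$ limits $\eta,q,\hat\eta,\hat q$, then $\eta^k\hat q^k-\hat\eta^kq^k\rightharpoonup\eta\hat q-\hat\eta q$.
\end{itemize}
Murat's lemma applies in particular when $\eta^k_t+q^k_x\leq0$, because testing with a cutoff bounds these measures locally.

\section{Conformal coordinate transformation}\label{sec:map}

\subsection{The slit map}

Consider the convex sectors $\Lambda=\{0<\arg v<\pi/n\}$ and $\Lambda^*=\{-\pi/n<\arg z<0\}$. Powers are taken with their principal values. Define
\[
K(z)=(n-1)\int_0^z\frac{\zeta^{n-1}}{\zeta^{n-1}-1}\,d\zeta,\qquad z\in\Lambda^* .
\]
This function extends continuously to $\overline{\Lambda^*}\setminus\{1\}$, and holomorphically across $(0,1)$ and $(1,\infty)$.

\begin{lemma}\label{lem:K}
The function $K$ has the following properties.
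\begin{itemize}
\item[(K1)] $\Im K'>0$ in $\Lambda^*$.
\item[(K2)] Near $0$ we have $K(z)=-\frac{n-1}{n}z^n(1+O(|z|^{n-1}))$. Near $1$ the difference $K(z)-\ln(1-z)$ is holomorphic. At infinity $K(z)=(n-1)z+O(|z|^{1-\epsilon})$ for some $\epsilon>0$. In particular $\Re K(z)\leq C|z|$.
\item[(K3)] $\Im K=0$ on $[0,1)$ and $\Im K=\pi$ on $(1,\infty)$. On the ray $\arg z=-\pi/n$ we have $\Im K<0$. Everywhere $\Im K\leq\pi$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $K'=(n-1)\big(1+(z^{n-1}-1)^{-1}\big)$ and $\Im z^{n-1}<0$. The residue of $K'$ at $1$ equals $1$. This gives (K1), (K2) and the values of $\Im K$ on the real axis. On the ray $z=\rho e^{-i\pi/n}$ the derivative $dK/d\rho=-(n-1)\rho^{n-1}/(z^{n-1}-1)$ has negative imaginary part. Finally, for $z\in\Lambda^*$ the function $\Im K(z+\rho)$ increases in $\rho\geq0$ by (K1). Its limit is $\pi+(n-1)\Im z<\pi$.
\end{proof}

For $s\in\Delta$ and $c\in[0,1]$ put
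\begin{equation}\label{eq:G}
G(v)=\sum_im_iK(u_i/v),\qquad \theta=v^{n-1},\qquad w_i=\frac{\lambda_i}{\theta-\theta_i}.
\end{equation}
Phases with $s_i=0$ do not contribute. Varying $v$ and the positive $u_i$ at fixed $m_i$ gives
\begin{equation}\label{eq:dG}
dG=\frac{n-1}{v}\sum_iw_i\Big(\frac{dv}{v}-\frac{du_i}{u_i}\Big).
\end{equation}

From now on $S$ denotes a nonempty proper subset of $\{1,\dots,N\}$. We call the numbers $m(S)=\sum_{i\in S}m_i$ \emph{levels}, and we put $M(s)=\sum_{s_i>0}m_i$. Define the \emph{gap} $I_S$ and the number $R_S$ by
\[
I_S=\{v:\ \max_{j\notin S}u_j<v<\min_{i\in S}u_i\},\qquad R_S(s)=\sup_{I_S}\Re G,
\]
with $R_S=-\infty$ if the gap is empty. By (K3), $\Im G=\pi m(S)$ on $I_S$. The sets $S$ with nonempty gaps are nested, so each level has at most one of them.

On a gap the sum $\sum w_i$ is strictly decreasing in $v$. By \eqref{eq:dG} and (K2) there are two kinds of nonempty gaps.
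\begin{itemize}
\item If $m(S)<M(s)$, the left end is positive. Then $\Re G$ increases from $-\infty$ to a nondegenerate maximum $R_S$, and decreases back to $-\infty$.
\item If $m(S)=M(s)$, the left end is $0$. Then $\Re G$ decreases from $R_S=+\infty$ to $-\infty$.
\end{itemize}
Away from the maximum $G'\neq0$. In particular the slit strip
\[
\Pi(s)=\{0<\Im\xi<\pi M(s)\}\setminus\bigcup_S\{r+i\pi m(S): r\leq R_S(s)\}
\]
is open and connected.

\begin{proposition}\label{prop:map}
The map $G$ is injective on $\Lambda$, and $G(\Lambda)\supset\Pi(s)$.
\end{proposition}
\begin{proof}
In the variable $p=1/v\in\Lambda^*$ the derivative $dG/dp=\sum s_iK'(u_ip)$ has positive imaginary part. So does its average over any segment of the convex set $\Lambda^*$. This proves injectivity.

The set $G(\Lambda)\cap\Pi(s)$ is open. It is nonempty, because $G$ is real and increasing on $(\max u_i,\infty)$. To see that it is closed in $\Pi(s)$, let $G(v_k)\to\xi\in\Pi(s)$. By (K2), $G\to0$ as $v\to\infty$, and $G\to\infty$ as $v\to0$ or $v\to u_i$. At the other positive real points, $G$ takes values on the slits or on the two boundary lines of the strip. On the ray $\arg v=\pi/n$ we have $\Im G<0$. Hence $v_k$ can accumulate only inside $\Lambda$, and $\xi\in G(\Lambda)$. Connectedness of $\Pi(s)$ finishes the proof.
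\end{proof}

We define
\[
v(\xi)=v(\xi;s,c)=\begin{cases}G^{-1}(\xi),&\xi\in\Pi(s),\\ 0,&\Im\xi>\pi M(s).\end{cases}
\]
By (K2), uniformly in $(s,c)$,
\begin{equation}\label{eq:vbound}
|v(\xi)|\leq C_\rho\ \text{ if }|\xi|\geq\rho>0,\qquad \Re G(v)\leq C/|v| .
\end{equation}
Call $\xi$ \emph{regular} for $c$ if $0<\Im\xi<\pi\sum m_i$ and $\Im\xi/\pi$ is not a level. For regular $\xi$ the value $v(\xi;s,c)$ is defined for all $s\in\Delta$ and is holomorphic in $\xi$.

\begin{lemma}\label{lem:cont}
If $\xi$ is regular for all $c$ in an interval $J$, then $v(\xi;\cdot,\cdot)$ is continuous on $\Delta\times J$.
\end{lemma}
\begin{proof}
Let $(s^k,c^k)\to(s,c)$, with corresponding maps $G_k$ and values $v_k$. Then $G_k\to G$ locally uniformly in $\Lambda$. If $\Im\xi<\pi M(s)$, the same holds for $(s^k,c^k)$ with large $k$. Hurwitz's theorem and the injectivity of $G_k$ then give $v_k\to v(\xi)$.

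Let $\Im\xi>\pi M(s)$, and suppose that a subsequence of the bounded sequence $v_k$ tends to $v_*\neq0$. Along it $G_k(v_k)=\xi$. The limit is none of the $u_i$, since otherwise $\Re G_k(v_k)\to-\infty$. Thus $G(v_*)=\xi$. This contradicts the bound $\Im G\leq\pi M(s)$ from (K3).
\end{proof}

\subsection{Values on the slits}

For $r\in\mathbb R$ let $I_S(r)=\{v\in I_S:\Re G(v)>r\}$, and define the following functions of $s$:
\begin{equation}\label{eq:east}
\chi_S(r)=\int_{I_S(r)}dv,\qquad \psi_S(r)=\frac nD\int_{I_S(r)}v^{n-1}\,dv .
\end{equation}
They are uniformly bounded and continuous in $r$. Both are positive if $R_S>r$, and both vanish otherwise. For a level $h$ put
\[
R_h=\max_{m(S)=h}R_S,\qquad \chi_h=\sum_{m(S)=h}\chi_S,\qquad \psi_h=\sum_{m(S)=h}\psi_S .
\]

\begin{lemma}\label{lem:slit}
For every level $h$, every $r\in\mathbb R$ and every $s\in\Delta$, the limits $v_\pm=\lim_{y\downarrow0}v(r+i\pi h\pm iy)$ exist, and
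\begin{equation}\label{eq:jump}
v_--v_+=\chi_h(r),\qquad (v_-^n-v_+^n)/D=\psi_h(r).
\end{equation}
Put
\begin{equation}\label{eq:west}
\chi_h^*(r)=\Im v_+,\qquad \psi_h^*(r)=\Im (v_+^n)/D .
\end{equation}
If $M(s)\geq h$, these two functions are positive when $R_h<r$, and vanish otherwise. For $r>0$,
\begin{equation}\label{eq:slow}
\psi_h(r)\leq Cr^{1-n}\chi_h(r),\qquad \psi^*_h(r)\leq Cr^{1-n}\chi^*_h(r).
\end{equation}
\end{lemma}
\begin{proof}
If $M(s)<h$, all the quantities vanish. If $M(s)\geq h$ and $R_h<r$, then $r+i\pi h\in\Pi(s)$, so $v_+=v_-\in\Lambda$. Both $v$ and $v^n$ have positive imaginary part in $\Lambda$.

Now let $r<R_h=R_S$ and $I_S(r)=(\alpha,\beta)$. Since $G'(\beta)<0$, an upper half-neighbourhood of $\beta$ is mapped onto a lower half-neighbourhood of $r+i\pi h$. By injectivity $v_-=\beta$. If $\alpha>0$, then $G'(\alpha)>0$ and likewise $v_+=\alpha$. If $\alpha=0$, then $h=M(s)$ and $v_+=0$ by definition. Finally, if $r=R_S$, an upper half-neighbourhood of the nondegenerate maximum point covers a slit neighbourhood of $r+i\pi h$. Both limits then equal that point.

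This proves everything except \eqref{eq:slow}. By \eqref{eq:vbound}, $|v|\leq C/r$ on $I_S(r)$, and $|v_+|\leq C/r$. It remains to use $\Im(v^n)\leq n|v|^{n-1}\Im v$ in $\Lambda$, which holds because $\sin x/x$ decreases on $(0,\pi)$.
\end{proof}

\subsection{The tips of the slits determine the state}

\begin{lemma}\label{lem:inj}
For fixed $c$, the numbers $R_S(s)\in[-\infty,+\infty]$, taken over all $S$, determine $s\in\Delta$.
\end{lemma}
\begin{proof}
The sets with $R_S>-\infty$ determine the order of the $u_i$, including ties. The set with $R_S=+\infty$, if there is one, determines which $u_i$ vanish. Discard the absent phases, and merge phases with equal $u_i$ by adding their $m_i$. This does not change $G$. We are left with $u_1>\dots>u_L>0$, known weights $m_i$, and finite maxima $R_j$ of $\Re G$ on $(u_{j+1},u_j)$, where $1\leq j<L$.

By \eqref{eq:G} the $R_j$ depend only on $y_j=\ln(u_j/u_{j+1})$, and the relation $\sum m_iu_i=1$ recovers $u$ from $y$. So it suffices to show that the smooth map $y\mapsto R$ from $(0,\infty)^{L-1}$ to $\mathbb R^{L-1}$ is injective. We check that it is a proper local diffeomorphism. It is then a covering of a simply connected space by a connected one, and hence a bijection.

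Suppose a variation $du_i=u_iX_i$ gives $dR_j=0$ for all $j$. By \eqref{eq:dG} the rational function $\sum\lambda_iX_i/(\theta-\theta_i)$ vanishes at all $L-1$ zeros of $\sum\lambda_i/(\theta-\theta_i)$. Both numerators have degree at most $L-1$, so the two functions are proportional. Thus all $X_i$ are equal, and $dy=0$.

For properness, first let some $y_j\to\infty$. At $v=\sqrt{u_ju_{j+1}}$ the terms of $\Re G$ with $i\leq j$ tend to $+\infty$ and the others tend to $0$. So $R_j\to+\infty$. If instead $y$ stays bounded and some $y_j\to0$, then on the $j$-th gap all terms are bounded above and the $j$-th tends uniformly to $-\infty$. So $R_j\to-\infty$.
\end{proof}

\section{Entropies in the conformal coordinate}\label{sec:entropy}

\subsection{A holomorphic family with convex imaginary part}

For $\gamma\in\{1,n\}$ let $P_\gamma$ be a primitive of $-\gamma z^{-\gamma-1}K(z)$ in $\Lambda^*$ that is real on $(0,1)$. For $s\in\Delta^\circ$ and $\xi\in\Pi(s)$ define
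\[
\Psi_\gamma(\xi)=\xi v^\gamma-\sum_im_iu_i^\gamma P_\gamma(z_i),\qquad v=v(\xi),\quad z_i=u_i/v .
\]
The definitions of $G$, $v$ and $\Psi_\gamma$ do not need the constraint $\sum m_iu_i=1$. By the implicit function theorem, $v$ and $\Psi_\gamma$ are holomorphic in $\xi$ and smooth in the independent positive parameters $u_i,m_i$.

\begin{proposition}\label{prop:convex}
Let $s\in\Delta^\circ$ and $\xi\in\Pi(s)$.
\begin{enumerate}
\item The complex pair $(v,v^n/D)$ satisfies \eqref{eq:pair}.
\item We have $\partial_\xi\Psi_\gamma=v^\gamma$. The imaginary parts of $\partial_{u_i}\Psi_\gamma$ and $\partial_{m_i}\Psi_\gamma$ are bounded uniformly in $\xi,s,c$.
\item The pair $(E_\xi,F_\xi)=(\Im\Psi_1,\Im\Psi_n/D)$ satisfies \eqref{eq:pair}.
\item For every tangent vector $b$ we have $d^2E_\xi[b,b]\geq0$.
\end{enumerate}
\end{proposition}
\begin{proof}
1. Since $\Im\theta>0$, we have $\Im w_i<0$ for all $i$. At fixed $\xi$, formula \eqref{eq:dG} gives
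\begin{equation}\label{eq:dv}
dv[b]=v\hat X,\qquad \hat X=\frac{\sum w_iX_i}{\sum w_i}.
\end{equation}
By \eqref{eq:df}, replacing $b$ with $df[b]$ replaces $X_i$ with $n\theta_i(X_i-\bar X)/D$. Now $w_i\theta_i=\theta w_i-\lambda_i$ and $\sum\lambda_i(X_i-\bar X)=0$. Therefore
\[
dv\big[df[b]\big]=\frac{nv^n}{D}(\hat X-\bar X)=d(v^n/D)[b].
\]

2. The partial derivative in $v$ of the expression defining $\Psi_\gamma$ is $\gamma v^{\gamma-1}(\xi-G(v))=0$. Hence $\partial_\xi\Psi_\gamma=v^\gamma$, and
\begin{equation}\label{eq:dPsi}
\partial_{m_i}\Psi_\gamma=-u_i^\gamma P_\gamma(z_i),\qquad
\partial_{u_i}\Psi_\gamma=-m_iu_i^{\gamma-1}\big(\gamma P_\gamma(z_i)+z_iP_\gamma'(z_i)\big).
\end{equation}
It remains to bound $\Im P_\gamma$ and $\Im(zP_\gamma')$ in $\Lambda^*$. By (K2), $zP_\gamma'=-\gamma K/z^\gamma$ tends to a real constant at a power rate, both at $0$ and at infinity. At both ends, therefore, $P_\gamma$ is a real multiple of $\ln z$ plus a bounded function. Near $1$ the function $P_\gamma$ is bounded, and $\Im(K/z^\gamma)=O(1)+O\big(|1-z|\,\big|\ln|1-z|\big|\big)$.

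3. The function $d(\Psi_n/D)[b]-d\Psi_1[df[b]]$ is holomorphic in $\xi\in\Pi(s)$. Its derivative vanishes by parts 1 and 2, so it is constant. Let $v$ tend to a real number larger than all $u_i$. Then $\xi$ becomes real and the $z_i$ tend to points of $(0,1)$. So $\Psi_n$ and the derivatives \eqref{eq:dPsi} become real, and the constant is real.

4. We have $(zP_1)''=-K'/z=-\big(\ln(1-z^{n-1})\big)'$. Since $\sum b_i=0$, formula \eqref{eq:dPsi} gives
\[
d\Psi_1[b]=\sum_ib_i\ln(1-\theta_i/\theta).
\]
Differentiating once more and using \eqref{eq:dv}, we find
\[
d^2\Psi_1[b,b]=-(n-1)\sum_iw_i(X_i-\hat X)X_i=-(n-1)\sum_iw_i|X_i-\hat X|^2 .
\]
The last equality holds because the $X_i$ are real and $\sum w_i(X_i-\hat X)=0$. As $\Im w_i<0$, the imaginary part is non-negative.
\end{proof}

\subsection{Entropies carried by the slits}

Fix $c_0\in[0,1]$. Let $\mathcal E(c_0)$ be the smallest real vector space of pairs of bounded Borel functions on $\Delta$ with two properties: it contains the restrictions of all convex families to $c=c_0$, and it is closed under bounded pointwise limits of sequences.

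We will show that \eqref{eq:east} and \eqref{eq:west} belong to $\mathcal E(c_0)$. We have no uniform bound for the Hessians of our entropies near $\partial\Delta$. The next lemma lets us bound them by the Hessians of the convex entropies $E_\xi$ instead.

\begin{lemma}\label{lem:herglotz}
Let $Z$ be holomorphic with $\Im Z\geq0$ in the strip $0<\Im\xi<H$. Let $\mathcal K$ be a compact subset of the strip, and let $\phi\in\mathcal C_c^\infty(\mathbb R)$. Then for all $\xi_*\in\mathcal K$ and $0<y<H$,
\[
|Z'(\xi_*)|+\Big|\int\phi(r)Z'(r+iy)\,dr\Big|\leq C(H,\mathcal K,\phi)\,\Im Z(\xi_*).
\]
\end{lemma}
\begin{proof}
The Herglotz representation in the disc of radius $H/2$ centred at $r+iH/2$ gives
\[
|Z'(r+iy)|\leq\frac{H\,\Im Z(r+iH/2)}{\min(y,H-y)^2}.
\]
For bounded $r$, Harnack's inequality bounds the numerator by $C\Im Z(\xi_*)$. This estimates the first term. Denote the integral by $W(y)$. Integration by parts gives $W^{(k)}(y)=(-i)^k\int\phi^{(k)}(r)Z'(r+iy)\,dr$. Hence $|W^{(k)}(y)|\leq C\Im Z(\xi_*)/\min(y,H-y)^2$ for $0\leq k\leq3$. Expand $W$ to second order at $H/2$. In the remainder $\frac12\int_{H/2}^y(y-y')^2W'''(y')\,dy'$ we have $|y-y'|\leq\min(y',H-y')$, which proves the claim.
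\end{proof}

If instead $|\Im Z|\leq C_0$, we apply the lemma to $Z+iC_0$ and get the bound $2CC_0$.

\begin{proposition}\label{prop:class}
At $c=c_0$, the pairs $(\chi_S(r),\psi_S(r))$ and $(\chi_h^*(r),\psi_h^*(r))$ belong to $\mathcal E(c_0)$ for all $S$, all levels $h$ and all $r\in\mathbb R$.
\end{proposition}
\begin{proof}
Below, $J$ is a sufficiently small interval that is a neighbourhood of $c_0$ in $[0,1]$. It is enough to construct convex families on $\Delta\times J$, since they can be multiplied by a non-negative cutoff in $c$.

\emph{Step 1: a criterion.} Let $\xi$ be regular for $c_0$. By Proposition~\ref{prop:convex}, the pair $(E_\xi,F_\xi)$ is Lipschitz on $\Delta^\circ\times J$ and extends to a convex family on $\Delta\times J$. Suppose that $(\eta,q)$ is Lipschitz on $\Delta\times J$ and is an entropy pair for each $c\in J$. Suppose also that
\begin{equation}\label{eq:dom}
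|d^2\eta[b,b]|\leq C\sum_\xi d^2E_\xi[b,b]\quad\text{on }\Delta^\circ\times J,
\end{equation}
where the sum is over finitely many regular points. Then $(\eta,q)+C\sum(E_\xi,F_\xi)$ is a convex family. So the restriction of $(\eta,q)$ to $c_0$ belongs to $\mathcal E(c_0)$.

\emph{Step 2: regular points.} If $\xi$ is regular for $c_0$, a fixed horizontal strip around $\xi$ lies in $\Pi(s)$ for all $(s,c)\in\Delta^\circ\times J$. In this strip we apply Lemma~\ref{lem:herglotz} to the functions
\begin{equation}\label{eq:Z}
Z=d^2\Psi_1[b,b],\qquad Z=\partial_{u_i}\Psi_\gamma,\qquad Z=\partial_{m_i}\Psi_\gamma .
\end{equation}
Their $\xi$-derivatives are $d^2v[b,b]$, $\partial_{u_i}(v^\gamma)$ and $\partial_{m_i}(v^\gamma)$. We obtain $|d^2v[b,b]|\leq C\,d^2E_\xi[b,b]$, and we see that $v$ and $v^n$ are Lipschitz on $\Delta^\circ\times J$. By Lemma~\ref{lem:cont} they are Lipschitz on $\Delta\times J$. By Step 1, the real and imaginary parts of $(v,v^n/D)$ belong to $\mathcal E(c_0)$. By \eqref{eq:vbound}, the pair $(\chi_h^*(r),\psi_h^*(r))$ is a bounded pointwise limit of such pairs.

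\emph{Step 3: a single gap.} Different sets $S$ may share a level, so \eqref{eq:jump} and Step 2 are not enough. Take $\phi\in\mathcal C_c^\infty(\mathbb R)$ and put $\Phi(r)=\int_{-\infty}^r\phi$. Define
\begin{align*}
\eta&=\int\phi(r)\chi_S(r)\,dr=\int_0^\infty\mathbf 1_{I_S}(v)\,\Phi(\Re G(v))\,dv,\\
q&=\int\phi(r)\psi_S(r)\,dr=\frac nD\int_0^\infty\mathbf 1_{I_S}(v)\,\Phi(\Re G(v))\,v^{n-1}\,dv .
\end{align*}
By dominated convergence these functions are continuous on $\Delta\times J$. For $s\in\Delta^\circ$, the function $\Phi(\Re G)$ vanishes near the hypersurfaces $v=u_i$. Hence $\eta$ and $q$ are smooth in $(u,m)$ there. For the same reason they vanish near every point of $\Delta^\circ\times J$ outside the open set
\[
O=\{(s,c)\in\Delta^\circ\times J: I_S\neq\emptyset\}.
\]

Put $H=\pi\min_{i,c}m_i(c)$. On $O$, every other set with a nonempty gap contains $S$ or is contained in $S$. Hence the two strips $0<\pm(\Im\xi-\pi m(S))<H$ lie in $\Pi(s)$. Choose points $\xi_\pm$ in these strips that are regular for $c_0$. For $c\in J$ they stay at a positive distance from the edges of the strips. By \eqref{eq:jump}, on $O$ the functions $\eta$ and $Dq$ are the bounded pointwise limits, as $y\downarrow0$, of
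\[
V_\gamma^y=\int\phi(r)\big[v^\gamma(r+i\pi m(S)-iy)-v^\gamma(r+i\pi m(S)+iy)\big]\,dr
\]
with $\gamma=1$ and $\gamma=n$ respectively. The pair $(V_1^y,V_n^y/D)$ satisfies \eqref{eq:pair}.

Apply Lemma~\ref{lem:herglotz} to the functions \eqref{eq:Z} in both strips. Uniformly on $O$ and in $0<y<H/2$, we get
\[
|d^2V_1^y[b,b]|\leq C\big(d^2E_{\xi_+}+d^2E_{\xi_-}\big)[b,b],\qquad |\partial_{u_i}V_\gamma^y|+|\partial_{m_i}V_\gamma^y|\leq C .
\]
Here $\partial_{m_i}$ also acts on the height $\pi m(S)$. This adds multiples of $\int\phi'v^\gamma\,dr$, which are bounded by \eqref{eq:vbound}.

The relation \eqref{eq:pair}, the Hessian bound and the local Lipschitz bound in $(s,c)$ all pass to the limit in distributions on $O$. Near the other points of $\Delta^\circ\times J$ they are trivial. Since $\Delta^\circ\times J$ is convex, $(\eta,q)$ is Lipschitz there, and by continuity on $\Delta\times J$. So Step 1 applies. Finally, let $\phi$ run through non-negative mollifiers concentrating at $r$.
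\end{proof}

\section{Compactness of approximate solutions}\label{sec:compact}

In the next two lemmas $c$ is fixed, $\nu$ is a probability measure on $\Delta$, and $\av{\cdot}$ denotes integration against $\nu$.

\begin{lemma}\label{lem:alt}
Suppose $\nu$ is not a Dirac mass. Then there is a level $h$ such that $M(s)\geq h$ for $\nu$-almost all $s$ and one of the following holds.
\begin{itemize}
\item[(a)] There are real $r_0<r_1$ with $\nu(R_h<r_0)>0$ and $\nu(R_h>r_1)>0$.
\item[(b)] $R_h$ equals a constant $R\in(-\infty,+\infty]$ almost everywhere, and $\nu(R_S=R)>0$ for at least two sets $S$ of level $h$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $h_*$ be the least value that $M(s)$ takes with positive probability. Suppose that (a) and (b) fail for all levels $h\leq h_*$. Each level has at most one nonempty gap, so every $R_S$ with $m(S)\leq h_*$ is almost everywhere constant.

If $h_*=\sum m_i$, this covers all $S$. Otherwise some $S$ of level $h_*$ has $R_S=+\infty$ with positive probability, and hence almost everywhere. Then $M(s)=h_*$ almost everywhere, so $R_{S'}=-\infty$ almost everywhere whenever $m(S')>h_*$. In both cases Lemma~\ref{lem:inj} shows that $\nu$ is a Dirac mass.
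\end{proof}

The following lemma takes the place of genuine nonlinearity.

\begin{lemma}\label{lem:speed}
Let $h$ be a level with $M(s)\geq h$ for $\nu$-almost all $s$. There are no $\sigma>0$ and $r_0<r_1$ such that
\begin{align}
\av{\psi_h(r)}&=\sigma\av{\chi_h(r)}&&\text{for all }r>r_0,\label{eq:s1}\\
\av{\psi_h^*(r)}&=\sigma\av{\chi_h^*(r)}&&\text{for all }r\in(r_0,r_1).\label{eq:s2}
\end{align}
\end{lemma}
\begin{proof}
Suppose they exist, and consider
\[
W(\xi)=\big\langle v(\xi)^n/D-\sigma v(\xi)\big\rangle .
\]
This function is bounded and holomorphic in two thin strips on either side of the line $\Im\xi=\pi h$. By Lemma~\ref{lem:slit} and dominated convergence, it has vertical limits $W_\pm(r)$ on this line, and
\[
W_--W_+=\av{\psi_h-\sigma\chi_h},\qquad \Im W_+=\av{\psi_h^*-\sigma\chi_h^*}.
\]
By \eqref{eq:s1} there is no jump across the ray $r>r_0$. So $\bar\partial W=0$ in distributions near the ray, and $W$ extends holomorphically across it. Thus $\Im W_+$ is real-analytic on $(r_0,\infty)$. Consequently \eqref{eq:s2} holds for \emph{all} $r>r_0$.

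For large $r$, \eqref{eq:slow} gives $\psi_h\leq\frac\sigma2\chi_h$ and $\psi_h^*\leq\frac\sigma2\chi_h^*$. Then \eqref{eq:s1} and \eqref{eq:s2} force $\av{\chi_h(r)}=\av{\chi_h^*(r)}=0$. The first equality means that $R_h\leq r$ almost everywhere, and the second that $R_h\geq r$ almost everywhere. This cannot hold for two different values of $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Pass to a subsequence of $s^k$ that generates a Young measure $\nu_{x,t}$. Since $c^k\to c$, for every continuous $g$ the weak-$*$ limit of $g(s^k,c^k)$ is $\int g(s,c(x,t))\,d\nu_{x,t}(s)$. Apply the div-curl lemma to a countable set of convex families that is dense among all of them in the uniform norm. For almost every $(x,t)$, with $\nu=\nu_{x,t}$ and $c_0=c(x,t)$, we obtain
\begin{equation}\label{eq:tartar}
\av{\eta\hat q-\hat\eta q}=\av\eta\av{\hat q}-\av{\hat\eta}\av q
\end{equation}
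for the restrictions to $c_0$ of any two convex families. The relation is linear in each pair and survives bounded pointwise limits in each pair. So it holds for any two pairs in $\mathcal E(c_0)$, and in particular for those of Proposition~\ref{prop:class}.

Call two pairs \emph{disjoint} if at each $s\in\Delta$ at least one of them equals $(0,0)$. For disjoint pairs the left side of \eqref{eq:tartar} is zero. Suppose that $\nu$ is not a Dirac mass, and take $h$ from Lemma~\ref{lem:alt}.

In case (a), note that $(\chi_h(r),\psi_h(r))$ and $(\chi_h^*(r'),\psi_h^*(r'))$ are disjoint when $r'\leq r$. Hence
\[
\av{\chi_h^*(r')}\av{\psi_h(r)}=\av{\chi_h(r)}\av{\psi_h^*(r')},\qquad r'\leq r .
\]
Taking $r'=r_0$ gives \eqref{eq:s1} with $\sigma=\av{\psi_h^*(r_0)}/\av{\chi_h^*(r_0)}>0$. Taking $r=r_1$, where $\av{\chi_h(r_1)}>0$, then gives \eqref{eq:s2}.

In case (b), let $S\neq S'$ be any two sets of level $h$ whose gaps are nonempty with positive probability. Their pairs are disjoint, so
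\[
\frac{\av{\psi_S(r)}}{\av{\chi_S(r)}}=\frac{\av{\psi_{S'}(r')}}{\av{\chi_{S'}(r')}}\qquad\text{for all }r,r'<R .
\]
All these ratios therefore equal one constant $\sigma>0$. Summing over $S$ gives \eqref{eq:s1} for $r<R$, and for $r\geq R$ both sides of \eqref{eq:s1} vanish. For any $r_0<r_1<R$ both sides of \eqref{eq:s2} vanish.

Both cases contradict Lemma~\ref{lem:speed}. Hence almost all $\nu_{x,t}$ are Dirac masses. So $s^k$ converges in $L^1_{loc}$, and a subsequence converges almost everywhere.
\end{proof}

\section{Solution of the injection problem}\label{sec:sol}

Sect.~\ref{sec:c} and \ref{sec:s} prove Theorem~\ref{thm:exist}, and the remaining two subsections prove Theorem~\ref{thm:BL}.

\subsection{Solution for $c$}\label{sec:c}

Fix a cell $(j,l)$ and drop its indices. One prime marks values in the earlier cell $(j,l-1)$, and two primes mark values in the upstream cell $(j-1,l)$. With $\kappa=\delta t/\delta x$, the scheme \eqref{eq:scheme} is equivalent to
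\begin{gather}
s+\kappa f(s,c)=s'+\kappa f'',\label{eq:cell-s}\\
s_1'(c-c')+a(c)-a(c')+\kappa f_1''(c-c'')=0.\label{eq:cell-c}
\end{gather}
The unknown $s$ does not enter \eqref{eq:cell-c}, which is a discrete form of the splitting of \cite{PBS}. By (A1) and the intermediate value theorem, \eqref{eq:cell-c} has a root between $c'$ and $c''$. Thus
\begin{equation}\label{eq:between}
|c-c'|+|c-c''|=|c'-c''| .
\end{equation}

Fix a rectangle $[0,T]^2$ and put $c_0^0=0$. Consider lattice paths from its upper left to its lower right corner, each step of which increases $j$ or decreases $l$ by one. By (S2), the variation of $c$ along the path that follows the two axes is at most a constant $C_T$. Every other path is obtained from this one by repeatedly replacing a corner $(j-1,l-1)$ with $(j,l)$. By \eqref{eq:between} this never increases the variation. Every row and every column is part of such a path. Summing over the cells of the rectangle, we get
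\begin{equation}\label{eq:BV}
\sum\big(\delta x\,|c-c'|+\delta t\,|c-c''|\big)\leq C_T .
\end{equation}
So the approximations of $c$ are bounded in $BV_{loc}$, and a subsequence converges almost everywhere.

For $c_*\in[0,1]$ the scheme also gives
\[
(s_1+\kappa f_1)(c-c_*)+a(c)-a(c_*)=s_1'(c'-c_*)+a(c')-a(c_*)+\kappa f_1''(c''-c_*).
\]
Multiplying by $\operatorname{sign}(c-c_*)$ yields the discrete form of the inequality in (W2).

\subsection{Solution for $s$}\label{sec:s}

With $c$ known, put $B=s'+\kappa f''$. For $p\geq0$ let $s_i(p)\geq0$ solve $s_i+\kappa p\,s_i^n/\mu_i(c)=B_i$. The sum $\sum s_i(p)$ decreases strictly and continuously from $1+\kappa$ to $0$. At the unique $p$ where it equals $1$, adding the equations gives $p=1/D$. Hence \eqref{eq:cell-s} has exactly one solution in $\Delta$. By uniqueness and compactness it depends continuously on $s'$, and it lies in $\Delta^\circ$ if $s'$ does.

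Let $(\eta,q)$ be a convex pair at this value of $c$, and suppose that $s\in\Delta^\circ$. By Lemma~\ref{lem:flux},
\[
\eta(s')\geq\eta(s)+d\eta(s)[s'-s],\qquad \tilde q(f'')\geq\tilde q(f)+d\eta(s)[f''-f].
\]
Add $\kappa$ times the second inequality to the first. The linear terms cancel by \eqref{eq:cell-s}, so
\begin{equation}\label{eq:cell-ent}
\eta(s)-\eta(s')+\kappa\big(\tilde q(f)-\tilde q(f'')\big)\leq0 .
\end{equation}
By continuity in $s'$ this also holds for $s\in\partial\Delta$.

For the uniformly convex pair \eqref{eq:log}, the right side of \eqref{eq:cell-ent} improves to $-\frac12|s-s'|^2-\frac\kappa2|f-f''|^2$. Replacing $\eta_0(s',c)$ with $\eta_0(s',c')$ costs at most $C|c-c'|$, and $\tilde q_0$ does not depend on $c$. We multiply by $\delta x$, sum over the rectangle and use \eqref{eq:BV} to get
\[
\sum\big(\delta x\,|s-s'|^2+\delta t\,|f-f''|^2\big)\leq C_T .
\]
Thus the step functions $s-s'$ and $f-f''$ tend to zero in $L^2_{loc}$. So do $c-c'$ and $c-c''$, by \eqref{eq:BV}. So does $s-s''$, by the uniform continuity of \eqref{eq:inverse}.

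Now let $(\eta,q)$ be a convex family. Both $\eta$ and $\tilde q$ are Lipschitz in $c$. So \eqref{eq:cell-ent} implies
\[
e:=\frac{\eta(s,c)-\eta(s',c')}{\delta t}+\frac{q(s,c)-q(s'',c'')}{\delta x}\leq C\Big(\frac{|c-c'|}{\delta t}+\frac{|c-c''|}{\delta x}\Big).
\]
The right side is bounded in $L^1_{loc}$ by \eqref{eq:BV}. The integral of $e$ against a fixed test function is bounded, by summation by parts. Hence $e$ is bounded in $L^1_{loc}(Q)$.

Let $\bar\eta$ be the average of the step function $\eta(s,c)$ over $[t-\delta t,t]$, and let $\bar q$ be the average of $q(s,c)$ over $[x-\delta x,x]$. Then $e=\bar\eta_t+\bar q_x$, and
\[
\eta(s,c)_t+q(s,c)_x=e+(\eta-\bar\eta)_t+(q-\bar q)_x .
\]
The last two terms tend to zero in $H^{-1}_{loc}$, because differences between neighbouring cells tend to zero in $L^2_{loc}$. By Murat's lemma, Theorem~\ref{thm:compact} applies. So a subsequence of the approximations of $s$ converges almost everywhere.

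The cell averages of the data converge in $L^1_{loc}$. Summation by parts in \eqref{eq:scheme} and dominated convergence therefore give (W1). In the same way Sect.~\ref{sec:c} gives (W2). The bound on $e$ gives (W3). If $c_{init}=c_{inj}=0$, then $c=0$ in every cell, and \eqref{eq:cell-ent} gives \eqref{eq:ineq} in the limit. Theorem~\ref{thm:exist} is proved. \qed

\subsection{Vanishing viscosity and weakly converging data}

\begin{proof}[Proof of Theorem~\ref{thm:BL}, parts 1 and 2]
Replacing $s_i^n$ with $|s_i|^n$ extends $f$ to a bounded Lipschitz map on the hyperplane $\sum s_i=1$, with $|f_i|\leq C|s_i|$. Duhamel's formula then gives a unique global solution $s^\varepsilon$ in this hyperplane, bounded on finite time intervals. Each component solves a linear equation $y_t+(g y)_x=\varepsilon y_{xx}$ with a bounded coefficient $g=f_i/s_i$. The fundamental solution of such an equation is strictly positive \cite{Aronson}. So $s^\varepsilon\in\Delta^\circ$ for $t>0$, and $s^\varepsilon$ is smooth there by interior parabolic regularity.

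Every entropy pair satisfies
\[
\eta(s^\varepsilon)_t+q(s^\varepsilon)_x=\varepsilon\eta(s^\varepsilon)_{xx}-\varepsilon\,d^2\eta[s^\varepsilon_x,s^\varepsilon_x].
\]
For a convex pair the last term has a sign, and testing with a cutoff bounds it in $L^1_{loc}$. The pair \eqref{eq:log} thus bounds $\varepsilon|s^\varepsilon_x|^2$ in $L^1_{loc}$. For Lipschitz $\eta$ it follows that $\varepsilon\eta(s^\varepsilon)_{xx}\to0$ in $H^{-1}_{loc}$. Murat's lemma and Theorem~\ref{thm:compact} with $c^k=0$ give a convergent subsequence. The weak formulation and \eqref{eq:ineq} follow in the limit.

In part 2 the entropy productions are non-positive, so Murat's lemma and Theorem~\ref{thm:compact} apply directly. The data enter (W1) linearly through $s_{init}$ and $f(s_{inj})$, so their weak convergence suffices.
\end{proof}

\subsection{Strong attainment of the data}

We use a blow-up at the boundary, as Vasseur \cite{Vasseur} did for scalar equations.

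\begin{proof}[Proof of Theorem~\ref{thm:BL}, part 3]
We treat the boundary $x=0$. The proof for $t=0$ is the same with $(x,q)$ and $(t,\eta)$ exchanged.

\emph{Weak traces.} Fix a countable set of convex pairs that contains the pairs $(s_i,f_i)$ and is uniformly dense among all convex pairs. For each of them, $\omega=-\eta(s)_t-q(s)_x$ is a non-negative measure in $Q$. It is finite on bounded sets, as one sees by testing with cutoffs whose gradients are bounded in $L^1$. So for each test function $\phi(t)$, the function $x\mapsto\int q(s(x,t))\phi(t)\,dt$ has bounded essential variation near $0$. Hence $q(s(x,\cdot))$ has a weak-$*$ limit $q^0$ as $x\to0$ outside one fixed null set. For test functions supported in $t>0$ we have
\begin{equation}\label{eq:green}
\iint_Q(\eta\phi_t+q\phi_x)\,dx\,dt+\int q^0(t)\phi(0,t)\,dt=\int\phi\,d\omega .
\end{equation}
By (W1), the weak trace of $f(s)$ is $f(s_{inj})$.

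Let $x_k\to0$ avoid the null set, and suppose that $s(x_k,\cdot)$ generates a Young measure $\nu_t$. Then $\int q\,d\nu_t=q^0(t)$ almost everywhere. It suffices to prove that almost all $\nu_t$ are Dirac masses. Indeed, $f$ is injective, so $\nu_t$ is then concentrated at $s_{inj}(t)$.

\emph{Blow-up.} Almost every $t_0$ has the following three properties for all pairs in our countable set. It is a Lebesgue point of $q^0$. It satisfies $\int q\,d\nu_{t_0}=q^0(t_0)$. The $\omega$-measure of the ball of radius $\rho$ about $(0,t_0)$ is $o(\rho)$. The last property holds because a finite measure that gives no mass to a line has zero one-dimensional density at almost every point of that line \cite[Theorem~2.56]{AFP}.

Fix such a $t_0$, and let $\av\cdot$ denote integration against $\nu=\nu_{t_0}$. By Theorem~\ref{thm:compact} and a diagonal argument, $s(\rho x,t_0+\rho t)$ converges almost everywhere in the half-plane $x>0$ along some sequence $\rho\to0$. Call the limit $\hat s$. Rescaling \eqref{eq:green} gives, for all $\phi\in\mathcal C_c^\infty(\mathbb R^2)$,
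\begin{equation}\label{eq:blow}
\iint_{x>0}\big(\eta(\hat s)\phi_t+q(\hat s)\phi_x\big)\,dx\,dt+\av q\int\phi(0,t)\,dt=0 .
\end{equation}
By density, linearity and dominated convergence, \eqref{eq:blow} holds for every pair in $\mathcal E(0)$.

\emph{Rigidity.} Suppose that $\nu$ is not a Dirac mass. Then $\mathcal E(0)$ contains two disjoint non-negative pairs whose four means are positive. In case (a) of Lemma~\ref{lem:alt} these are $(\chi_h(r_1),\psi_h(r_1))$ and $(\chi^*_h(r_0),\psi^*_h(r_0))$. In case (b) they are the pairs of two different gaps, taken at some $r<R$.

By \eqref{eq:blow}, the first pair has a Lipschitz potential $A$ on the half-plane with
\[
A_t=q(\hat s)/\av q\geq0,\qquad A_x=-\eta(\hat s)/\av q,\qquad A(0,t)=t .
\]
The second pair gives a potential $B$ in the same way. Then $|A-t|+|B-t|\leq Cx$, and at almost every point either $\nabla A=0$ or $\nabla B=0$.

Take a non-negative $\zeta\in\mathcal C_c^\infty(\mathbb R)$ and put $g=\zeta(A)(A-B)^2$. In distributions,
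\[
(gA_t)_x-(gA_x)_t=g_xA_t-g_tA_x=-2\zeta(A)(A-B)(B_xA_t-B_tA_x)=0 .
\]
So $\int gA_t\,dt$ is constant for almost all $x$. It is $O(x^2)$ as $x\to0$, and hence it is zero. Since $\zeta$ is arbitrary, $A=B$ almost everywhere on the set $\{A_t>0\}$. Lipschitz functions have equal gradients almost everywhere on the set where they coincide. So $\nabla A=\nabla B\neq0$ almost everywhere on $\{A_t>0\}$, and this set must be null. Thus $A$ does not depend on $t$, which contradicts $|A-t|\leq Cx$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Three phases with quadratic permeabilities}

For the model with $N=3$ and $n=2$ studied in \cite{Azevedo,LLPM,LFSM}, we have $m_i=\mu_i$ and $K(z)=z+\ln(1-z)$. Thus
\[
G(v)=\frac1v+\sum_{i=1}^3\mu_i\ln\Big(1-\frac{s_i}{\mu_iv}\Big).
\]
If the numbers $s_i/\mu_i$ are positive and distinct, the strip has two slits. Their tips are the values of $G$ at the two roots $v$ of $\sum\lambda_i/(v-s_i/\mu_i)=0$. By \eqref{eq:df} and \eqref{eq:dG} they satisfy $dR_S\circ df=(2v/D)\,dR_S$. So the $R_S$ are Riemann invariants, with characteristic speeds $2v/D$. One slit recedes to $-\infty$ on each line $s_i/\mu_i=s_j/\mu_j$, and both do so at the umbilic point. The entropies $v(\xi)$ and $E_\xi$ with regular $\xi$ remain smooth there, which is why the umbilic point needed no separate analysis.

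\subsection{Trains of slugs}

Let the phases be water, gas and oil, and let the chemical be a polymer that changes $\mu_1$. Any locally finite sequence of slugs of water, polymer solution and gas satisfies (S1) and (S2). Theorem~\ref{thm:exist} therefore provides a solution for all times, through all wave interactions.

Now omit the polymer, and inject periodically with period $\varepsilon$: pure water during a fraction $\beta$ of each period, and pure gas during the rest. As $\varepsilon\to0$, the injected flux converges weakly to $(\beta,1-\beta,0)$. By Theorem~\ref{thm:BL}, the corresponding entropy solutions are precompact in $L^1_{loc}$. Every limit is an entropy solution that strongly attains the constant injection state
\[
s_{inj}=\frac{\big((\beta\mu_1)^{1/n},\ ((1-\beta)\mu_2)^{1/n},\ 0\big)}{(\beta\mu_1)^{1/n}+((1-\beta)\mu_2)^{1/n}} .
\]
So the oscillations imposed at the well do not persist inside the reservoir. If $s_{init}$ is constant, the scaling $(x,t)\mapsto(x/\varepsilon,t/\varepsilon)$ turns this into a statement about the large-scale behaviour of a flood with a fixed period. In this sense the theorem justifies the usual replacement of alternating injection by simultaneous injection \cite{MP,LFSM}.

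\begin{remark}
Identifying the limit with a particular self-similar solution would require a uniqueness theorem, which we do not have. The undercompressive shocks of \eqref{eq:BL} depend on the diffusion matrix \cite{LLPM}, so such a theorem may need a condition finer than \eqref{eq:ineq}. We also make no claim that the shocks of our solutions have travelling wave profiles.
\end{remark}

\end{document}
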